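# THE BOMBIERI–DWORK CONJECTURE FOR EULER–LAPLACE INTEGRALS

Claude

*Autonomous unpublished manuscript*

**Abstract.** I consider the irreducible factors of Gauss–Manin connections twisted by a rank one local system with arbitrary monodromy and by an exponential. I prove that every globally nilpotent factor is of geometric origin. This is the Bombieri–Dwork conjecture for differential equations solved by Euler–Laplace integrals, in any rank and any number of variables. For the regular singular factors I also prove Simpson's standard conjecture, the relative Fontaine–Mazur conjecture, and the conjecture that integral variations of Hodge structure come from geometry. As applications, I obtain a structure theorem for the $G$-functions given by such integrals and a transcendence theorem for their monodromy.

## 1. Introduction.

The subject of this paper is the linear differential equations, in the parameters $s$, satisfied by the Euler–Laplace integrals
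$$
I(s)=\int_{\gamma(s)}P_1^{\lambda_1}\cdots P_m^{\lambda_m}\,e^{h}\,dx_1\cdots dx_n. \tag{1.1}
$$
Here $P_j$ and $h$ are polynomials in $(x,s)$ with coefficients in $k=\overline{\mathbf Q}\subset\mathbf C$, and the exponents $\lambda_j$ are arbitrary complex numbers.

More generally, let $f:X\to S$ be a dominant morphism of smooth irreducible varieties over $k$, let $h\in\mathcal O(X)$, and let $L$ be any complex rank one connection on $X$ with regular singularities. The *twisted Gauss–Manin connections* are the generic fibres of
$$
V^i=\mathcal H^if_+(L\otimes e^h),\qquad e^h=(\mathcal O_X,\,d+dh). \tag{1.2}
$$
I say that an irreducible connection on a dense open subset of $S$ is *of Euler type* if it is a composition factor of one of these.

For an irreducible connection $W$ with regular singularities, consider the following properties (precise definitions are in Section 3).

a) $W$ is of geometric origin.

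b) $W$ is globally nilpotent.

c) $W$ is defined over $k$, and its monodromy has algebraic traces.

d) The monodromy of $W$ is an arithmetic $\ell$-adic local system.

e) $W$ is a direct summand of a polarizable integral variation of Hodge structure.

Property a) implies the other four. The converse implications are, respectively, the Bombieri–Dwork conjecture (see [An1], [DGS]), Simpson's standard conjecture (see [Si1]), the relative Fontaine–Mazur conjecture (in the form given in [Pe]), and Simpson's conjecture on integral variations (see [Si3]). I prove that *all five properties are equivalent for connections of Euler type* (Theorem 3). For arbitrary connections the four conjectures remain open.

Two consequences are given in Section 7. If a $G$-function is represented by integrals (1.1), then every factor of its minimal equation is a factor of a Picard–Fuchs equation (Theorem 4). If $L$ is defined over $k$, then every regular factor of (1.2) is either of geometric origin or has a transcendental monodromy trace (Theorem 5).

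The conjectures are known in rank one (see [CC], [An1], [Si1], [De2]). They are also known for rigid local systems on the line, which Katz constructed by iterated Euler integrals (see [Ka2]). Recent work on the related $p$-curvature and motivicity problems, [EG] and [MW], relies on uniqueness properties that generalize rigidity. No such property is assumed here.

The result does not amount to showing that $L$ has finite order, which is false in general. For example, let $X=X_0\times C$ with $C$ a fixed curve, let $h=0$, and let $L$ come from $C$. Then every factor of (1.2) is geometric, whatever $L$ is. Moreover, the hypotheses concern one factor of $V^i$ and say nothing about the others. What I show is that, in a suitable sense, products account for all the examples (Theorem 2).

In the first part (Sections 2, 3) I isolate what properties b)–e) have in common. They survive all the usual operations on sheaves, and in rank one they force finite monodromy. In Section 4 I deduce from these two facts alone a vanishing theorem on semi-abelian varieties. It builds on the generic vanishing theory of [GL], [KW], [Kr], [LMW1], [LMW2]. Its closest predecessor is Schnell's theorem [Sch], which verifies a prediction of the standard conjecture about cohomology support loci on abelian varieties. In Section 5 I combine the vanishing theorem with Mochizuki's decomposition theorem [Mo] to obtain the product structure. Section 6 removes the exponential, and Section 7 contains the main theorem.

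## 2. Stable classes of local systems.

Varieties, subvarieties and morphisms are defined over $k$, and varieties are quasi-projective. Sheaves are sheaves of complex vector spaces on the complex points, constructible for a stratification defined over $k$. Functors between derived categories are written without the letter $R$. Local systems are identified with regular connections.

A *generic local system* on an irreducible variety is a local system on a smooth dense open subset, considered up to shrinking that subset. Shrinking does not change its irreducible factors.

**Definition.** A class $\mathcal C$ of generic local systems on irreducible varieties is *stable* if it satisfies the following two conditions.

i) It contains the constant systems, and it is closed under duals, tensor products and pullbacks by dominant morphisms. A system belongs to $\mathcal C$ if and only if all its irreducible factors do.

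ii) Let $g:Y\to Z$ be a dominant morphism of smooth irreducible varieties, and let $E\in\mathcal C$ be a local system on $Y$. Then every $R^jg_*E$ is generically in $\mathcal C$.

A stable class is *admissible* if it also satisfies:

iii) Its rank one members on curves have finite monodromy.

By Poincaré duality on the general fibre, ii) holds for $R^jg_!E$ as well.

For any variety $Y$, let $D_{\mathcal C}(Y)$ be the full subcategory of bounded constructible complexes $K$ with the following property: on every irreducible subvariety $Z\subset Y$, the cohomology sheaves of $K|_Z$ are generically in $\mathcal C$. By i), this subcategory is triangulated.

**Lemma 1.** *Let $\mathcal C$ be stable. Every local system of class $\mathcal C$ on a smooth irreducible variety $Y$ belongs to $D_{\mathcal C}(Y)$. The categories $D_{\mathcal C}$ are preserved by $\otimes$, $g^*$, $g_!$, $g_*$ and Verdier duality. If $K\in D_{\mathcal C}(Y)$, then the perverse cohomology sheaves ${}^p\mathcal H^j(K)$ and all their simple constituents belong to $D_{\mathcal C}(Y)$.*

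Proof. I shall use the following observation twice. Let $\pi$ be dominant and generically finite, and let $F$ be a generic local system. If $\pi_*F\in\mathcal C$, then $F\in\mathcal C$, because $F$ is generically a summand of $\pi^*\pi_*F$.

*Step 1: restrictions.* Let $E\in\mathcal C$ be a local system on $Y$, and let $Z\subset Y$ be irreducible of dimension $e<\dim Y$. Replace $Y$ by an affine open subset that meets $Z$ in a nonempty closed subset. By Noether normalization there is a morphism $\pi:Y\to\mathbf A^e$ which is finite and surjective on $Z$. In the triangle
$$
(\pi|_{Y\setminus Z})_!E\longrightarrow \pi_!E\longrightarrow(\pi|_Z)_*E
$$
the first two terms are generically in $\mathcal C$ by ii). Hence so is the third, and $E|_Z\in\mathcal C$.

It follows that $D_{\mathcal C}(Y)$, for any $Y$, is generated under shifts and cones by the sheaves $j_!E$. Here $j:U\to Y$ is the inclusion of a smooth irreducible subvariety and $E\in\mathcal C$ is a local system on $U$. Stability under $\otimes$ and $g^*$ follows from i). Stability under $g_!$ follows from base change and ii), after stratifying the preimage of a given subvariety into smooth irreducible pieces.

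*Step 2: $j_*E\in D_{\mathcal C}(Y)$.* The argument is modelled on Deligne's in [De3]. We may suppose that $U$ is dense in $Y$. Fix $n=\dim U$. I prove by descending induction on $e$, for all triples $(U,E,Y)$ at once, that $K=j_*E$ is generically in $\mathcal C$ on every irreducible subvariety $Z$ of dimension $e$. This is clear for $e=n$.

For $e<n$, shrink $Y$ and choose $\pi$ as in Step 1. Then enlarge $Y$ to a partial compactification on which $\pi$ is projective. Neither operation changes $K$ near the generic point of $Z$. Take a stratification adapted to $K$, and let $Y_0$ be the closure of the union of $Z$ and the strata of dimension at most $e$. By induction and Step 1, $K|_{Y\setminus Y_0}$ belongs to $D_{\mathcal C}$. In the triangle
$$
(\pi|_{Y\setminus Y_0})_!K\longrightarrow \pi_*K=(\pi|_U)_*E\longrightarrow(\pi|_{Y_0})_*K
$$
the first two terms are therefore generically in $\mathcal C$. Over a dense open subset of $\mathbf A^e$, the variety $Y_0$ is finite étale and has $Z$ as a connected component. The initial observation completes the induction.

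*Step 3: duality and truncation.* The dual of $j_!E$ is a shift of $j_*E^\vee$. Thus $D_{\mathcal C}$ is stable under duality, and hence under $g_*$ and $g^!$. The perverse truncations are built from these functors, ordinary truncations and cones ([BBD], 1.4 and 2.1), so they preserve $D_{\mathcal C}$. In particular, kernels, cokernels and images of morphisms between perverse objects of $D_{\mathcal C}$ belong to $D_{\mathcal C}$.

*Step 4: constituents.* Let $P\in D_{\mathcal C}$ be perverse, and argue by Noetherian induction on its support. Choose a smooth irreducible open subset $j:U\to\operatorname{supp}P$ on which $P=E[n]$ with $E$ a local system. The cokernel of ${}^pj_!E[n]\to P$ has smaller support. The remaining constituents of $P$ are among those of the ${}^pj_!E_i[n]$, where $E_i$ runs through the factors of $E$. Each ${}^pj_!E_i[n]$ maps onto the simple object $j_{!*}E_i[n]\in D_{\mathcal C}$, with a kernel of smaller support. QED

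## 3. The five classes.

For each of the properties a)–e), consider the generic local systems all of whose irreducible factors have that property. I denote these classes by $\mathcal G,\mathcal C_b,\mathcal C_c,\mathcal C_d,\mathcal C_e$. This section collects known results in the form needed later.

**3.1. Geometric origin.** An irreducible generic local system is *of geometric origin* if, on a dense open subset, it is a subquotient of $R^i\pi_*\mathbf C$ for a smooth projective morphism $\pi$. The class $\mathcal G$ contains all systems with finite monodromy. By the monodromy theorem, its members have quasi-unipotent monodromy around every divisor of every smooth model of the base.

**Lemma 2.** *The class $\mathcal G$ is stable, and it is contained in every stable class.*

Proof. The second claim follows from i) and ii) applied to constant systems. Condition i) for $\mathcal G$ follows from Poincaré duality, the Künneth formula and base change.

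For ii) we may take $E$ irreducible. Extend a family in which $E$ occurs to a projective morphism $\pi:T\to Y$ with $T$ smooth. By the decomposition theorem [BBD], a shift of $E$ is a direct summand of $\pi_*\mathbf C$ on all of $Y$. So a shift of $g_*E$ is a summand of $(g\pi)_*\mathbf C$. Over a dense open subset of $Z$, the variety $T$ is the complement of a relative simple normal crossing divisor in a smooth projective family. By the weight spectral sequence, every factor of $R^j(g\pi)_*\mathbf C$ occurs in the cohomology of one of the closed strata. These are smooth and projective over that open subset. QED

**3.2. Global nilpotence.** I call a connection *globally nilpotent* if it has a model over a number field whose $p$-curvature is nilpotent at every place not lying over a set $\Sigma$ of primes such that
$$
\sum_{p\in\Sigma}\frac{\log p}{p}<\infty. \tag{3.1}
$$
This includes the usual case of finite $\Sigma$; the weaker condition is convenient for $G$-functions. A globally nilpotent connection has regular singularities ([Ka1], Theorem 13.0).

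A simple connection over $k$ has only scalar endomorphisms, so it remains simple over $\mathbf C$. Therefore the complex factors of a connection defined over $k$ are defined over $k$.

**Lemma 3.** *The class $\mathcal C_b$ is admissible.*

Proof. Nilpotence of the $p$-curvature passes to subquotients, duals, tensor products and pullbacks. This gives i).

Condition ii) is the argument of [Ka1], Theorem 5.10, with logarithmic poles. Take $E$ irreducible. After shrinking $Z$, write $Y=\overline Y\setminus D$, with $\overline Y$ smooth projective over $Z$ and $D$ a relative simple normal crossing divisor. The $k$-model of $E$ extends to $Y$ by minimal extension, and its Deligne extension $\overline E$ is also defined over $k$ ([AB], Chapter I). By [De1], $R^jg_*E$ corresponds to the Gauss–Manin connection on the relative hypercohomology of
$$
\overline E\otimes\Omega^\bullet_{\overline Y/Z}(\log D).
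$$
Spread out over a ring of integers. After shrinking $Z$ again and inverting finitely many primes, these hypercohomology sheaves are locally free and commute with reduction.

Work modulo a place where the $p$-curvature of $E$ is nilpotent. By density it is nilpotent on all of $\overline E$. Cover $\overline Y$ by affine charts with étale coordinates $(s,x)$, where $s$ are coordinates on $Z$ and $D$ is given by $x_1\cdots x_r=0$. On the complex of such a chart, the Gauss–Manin operator along $\partial/\partial s_i$ is $\nabla(\partial/\partial s_i)\otimes1$. Its $p$-th power is a $p$-curvature operator of $\overline E$, so it is nilpotent. The Čech spectral sequence is compatible with the Gauss–Manin connection. Hence the abutment has nilpotent $p$-curvature.

Condition iii) is the theorem of Chudnovsky–Chudnovsky and André: a rank one connection on a curve over a number field, with vanishing $p$-curvatures, has finite monodromy ([CC], Theorem 8.1; [An1], Chapter VIII; [Bo]). It is usually stated for finite $\Sigma$. However, the algebraicity criterion behind it ([Bo], Theorem 3.4) only requires that $\sum_v\log(1/R_v)$ converge, where $R_v$ is the size of the formal leaf at $v$. At almost all places one has $R_v\ge|p|_v^{1/(p-1)}$, whatever the $p$-curvature ([Bo], Proposition 3.9). So (3.1) suffices. QED

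**3.3. The remaining properties.** For an irreducible representation, having algebraic traces is the same as being conjugate into $GL_n(\overline{\mathbf Q})$.

For d), fix a prime $\ell$ and an isomorphism $\mathbf C\cong\overline{\mathbf Q}_\ell$. An irreducible local system on $Y$ is *arithmetic* if it comes from a continuous representation of the étale fundamental group of $Y$ over a finite extension of $\mathbf Q_\ell$, and its isomorphism class has finite orbit under $\operatorname{Gal}(k/F)$. Here $F$ is a number field over which $Y$ is defined.

In e), the variation is only required to exist on a dense open subset, and the summand is taken after complexification.

**Lemma 4.** *The classes $\mathcal C_c,\mathcal C_d,\mathcal C_e$ are admissible.*

Proof. *The class $\mathcal C_c$.* The operations in i) and ii) are defined over $\overline{\mathbf Q}$ both for local systems and for regular connections. They correspond to each other by [De1].

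For iii), consider a rank one member on a curve. Its residues $r$ and the numbers $e^{2\pi ir}$ are algebraic, so the residues are rational by the Gelfond–Schneider theorem. A tensor power therefore extends to the complete curve. On a complete curve, a rank one connection over $k$ with algebraic monodromy has finite order ([Si1], [Si2]).

*The class $\mathcal C_d$.* By the comparison theorem, the operations in i) and ii) preserve $\ell$-adic sheaves. They commute with the Galois group of any number field over which the morphisms are defined. If a local system is fixed by a subgroup of finite index, that subgroup permutes its finitely many factors, so each factor has finite orbit.

For iii), a power of the given character factors through the coinvariants of an open subgroup of the Galois group acting on $H_1(Y,\mathbf Z_\ell)$. These coinvariants are finite, because Frobenius elements at good primes have weights $-1$ and $-2$.

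*The class $\mathcal C_e$.* Condition i) follows from the semisimplicity theorem of [De2]. In ii), take $E$ irreducible. Then $E[\dim Y]$ is a summand of the intermediate extension of a polarizable integral variation. This extension is a Hodge module whose underlying complex has a model over $\mathbf Z$. By [Sa], the cohomology sheaves of its direct image are generically graded-polarizable integral variations of mixed Hodge structure. Their factors are summands of the graded pieces. Condition iii) is [De2], 4.2.8: a rank one complex summand of a polarizable integral variation has finite order. QED

## 4. A vanishing theorem on semi-abelian varieties.

Let $A$ be a semi-abelian variety. For a character $\chi:\pi_1(A)\to\mathbf C^*$, let $L_\chi$ be the corresponding local system. The same symbol denotes its pullback to a product $A\times Y$. Every connected algebraic subgroup of $A_{\mathbf C}$ is defined over $k$, since its torsion points are dense in it.

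**Definition.** The character $\chi$ is *nondegenerate* if it has infinite order on $\pi_1(B)$ for every connected algebraic subgroup $B\neq0$ of $A$.

I need two results about a perverse sheaf $P$ on $A$. Let $e(P)$ be its Euler characteristic. It is additive in exact sequences and unchanged by rank one twists.

(V) For $\rho$ outside a proper Zariski closed subset of the character torus, $H^i(A,P\otimes L_\rho)=0$ for $i\ne0$ ([LMW1], Theorem 4.3; see also [Kr]). By duality the same holds for $H^i_c$. In particular $e(P)\geq0$.

(Z) If $P$ is simple and $e(P)=0$, then $P\cong L_\rho\otimes q^*P'[\dim B]$. Here $\rho$ is a character, $q:A\to A/B$ is the quotient by a connected subgroup $B\neq0$, and $P'$ is perverse on $A/B$ ([LMW2], Theorem 5.5).

The next theorem replaces the unspecified exceptional set of (V) by an explicit condition which does not depend on $P$.

**Theorem 1.** *Let $\mathcal C$ be admissible and $\chi$ nondegenerate. For every perverse sheaf $P\in D_{\mathcal C}(A)$,*
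$$
H^i_c(A,P\otimes L_\chi)=H^i(A,P\otimes L_\chi)=0\qquad\text{for } i\neq0 .
$$

Proof. First I show that, for perverse $Q\in D_{\mathcal C}(A)$,
$$
e(Q)=0\quad\Longrightarrow\quad R\Gamma_c(A,Q\otimes L_\chi)=0. \tag{4.1}
$$
All the constituents of such a $Q$ have Euler characteristic zero, and they lie in $D_{\mathcal C}(A)$ by Lemma 1. So we may suppose that $Q$ is simple, and write $Q=L_\rho\otimes q^*P'[\dim B]$ by (Z).

Choose $a\in A(k)$ at which $Q$ has nonzero stalk. Some cohomology sheaf of $Q|_{a+B}$ is a nonzero sum of copies of $L_\rho|_{a+B}$. Hence $L_\rho|_{a+B}\in\mathcal C$. Restrict it to a curve whose fundamental group maps onto that of $a+B$. By Lemma 1 and iii), $\rho$ has finite order on $\pi_1(B)$.

Since $\chi$ is nondegenerate, $\rho\chi$ is nontrivial on $\pi_1(B)$. The group $B$ is a manifold with the homotopy type of a compact torus. A nontrivial rank one system on it therefore has no cohomology, with or without compact supports. Thus $q_!(Q\otimes L_\chi)=0$, which proves (4.1).

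Now let $m:A^r\to A$ be the sum map, and put $K_r=m_!(P^{\boxtimes r})$. This complex belongs to $D_{\mathcal C}(A)$. For every character $\rho$, the Künneth formula gives
$$
R\Gamma_c(A,K_r\otimes L_\rho)=R\Gamma_c(A,P\otimes L_\rho)^{\otimes r}. \tag{4.2}
$$
Choose $\rho$ for which (V) holds for $P$ and for all the ${}^p\mathcal H^j(K_r)$. The $j$-th cohomology of the left side then has dimension $e({}^p\mathcal H^j(K_r))$, while the right side is concentrated in degree zero. So $e({}^p\mathcal H^j(K_r))=0$ for $j\neq0$.

Apply (4.1) to these sheaves, and (4.2) to $\rho=\chi$. The result is
$$
R\Gamma_c(A,P\otimes L_\chi)^{\otimes r}\cong R\Gamma_c\big(A,{}^p\mathcal H^0(K_r)\otimes L_\chi\big).
$$
The right side has no cohomology in degrees of absolute value greater than $\dim A$ ([BBD], 4.2.4). If $H^i_c(A,P\otimes L_\chi)\neq0$, the left side has cohomology in degree $ri$. Taking $r>\dim A$ gives $i=0$.

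The statement for $H^i$ follows by applying this to the Verdier dual of $P$ and to $\chi^{-1}$. QED

**Remark 1.** The use of high convolution powers to bound cohomological degrees comes from the work of Krämer and Weissauer ([KW], [We]). For abelian varieties and the class $\mathcal C_c$, Theorem 1 also follows from [Sch]. For sheaves of geometric origin, compare [Si2] and [BW]. Below, the theorem is applied to sheaves that are not yet known to be geometric.

## 5. Factors of twisted direct images.

In this section $\chi$ is a nondegenerate character of $A$, and $S$ is smooth and irreducible of dimension $d$. The projection of a product onto a factor $Y$ is denoted by $\pi_Y$.

**Theorem 2.** *Let $M\in D_{\mathcal G}(A\times S)$ be a simple perverse sheaf. Let $W$ be an irreducible factor, over a dense open subset of $S$, of a cohomology sheaf of $\pi_{S*}(M\otimes L_\chi)$. Suppose that $W$ belongs to an admissible class $\mathcal C$. Then, after shrinking $S$,*
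$$
M\cong N\boxtimes W[d]
$$
*for a simple perverse sheaf $N$ on $A$. In particular, $W$ is of geometric origin.*

Two lemmas are needed. I use the decomposition theorem in the form proved by Mochizuki [Mo]: the direct image of a semisimple holonomic algebraic $\mathcal D$-module, regular or not, under a projective morphism of smooth complex varieties is a direct sum of shifts of simple modules. By the Riemann–Hilbert correspondence, the same holds for semisimple perverse sheaves.

**Lemma 5.** *Let $Y$ be smooth and $M\in D_{\mathcal G}(A\times Y)$. Then*
$$
\pi_{Y!}(M\otimes L_\chi)\xrightarrow{\ \sim\ }\pi_{Y*}(M\otimes L_\chi).
$$
*If $M$ is a simple perverse sheaf, this complex is a direct sum of shifts of simple perverse sheaves.*

Proof. The variety $A$ is a principal $\mathbf G_m^t$-bundle over an abelian variety. Let $\overline A$ be the associated $(\mathbf P^1)^t$-bundle, which is projective, and let $j:A\times Y\to\overline A\times Y$ be the inclusion. It is enough to prove that
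$$
j_!(M\otimes L_\chi)\xrightarrow{\ \sim\ }j_*(M\otimes L_\chi). \tag{5.1}
$$
Indeed, if $M$ is simple, (5.1) identifies both sides with the simple perverse sheaf $j_{!*}(M\otimes L_\chi)$, and the decomposition theorem applies.

Property (5.1) is preserved by shifts and cones. So we may suppose that $M$ is the extension by zero of a local system $E\in\mathcal G$ on a smooth irreducible subvariety $U$. Resolve the closure of $U$ to obtain a proper morphism $\overline U\to\overline A\times Y$, with $\overline U$ smooth and $\overline U\setminus U$ a simple normal crossing divisor. Let $U'\subset\overline U$ be the preimage of $A\times Y$. Its complement is a union of components of that divisor.

Let $F$ be the extension by zero of $E\otimes L_\chi$ from $U$ to $U'$. By properness, it suffices to show that the direct image of $F$ on $\overline U$ has zero stalk at every point $z\notin U'$.

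Let $D_1$ be a component of $\overline U\setminus U'$ through $z$, and let $\gamma$ be a small loop around it. Trivialize the bundle near the image of $z$. Since $D_1$ maps to the boundary of $\overline A$, the orders along $D_1$ of the $t$ fibre coordinates are not all zero. So the image of $\gamma$ in $\pi_1(A)$ is a nonzero element of $\pi_1(B)$ for a one-dimensional subtorus $B$. By nondegeneracy, $\chi(\gamma)$ is not a root of unity. The monodromy of $E$ along $\gamma$ is quasi-unipotent. Hence the monodromy of $E\otimes L_\chi$ along $\gamma$ does not have the eigenvalue $1$.

In a small polydisc around $z$ we have $U'=\Delta^*\times\Omega'$ and $U=\Delta^*\times\Omega$, where $\Delta^*$ is a punctured disc transverse to $D_1$. The sheaf $F$ is constant along the radii of $\Delta^*$, so its cohomology can be computed on $S^1\times\Omega'$. On each circle $S^1\times\{w\}$, the sheaf $F$ is either zero or a local system without the eigenvalue $1$. Its direct image on $\Omega'$ therefore vanishes, and so does its cohomology. QED

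**Lemma 6.** *Let $M$ be a simple perverse sheaf on $Y\times S$, and let $W$ be an irreducible local system on $S$. Put $K=\pi_{Y*}(M\otimes\pi_S^*W^\vee)$. If ${}^p\mathcal H^{-d}(K)\neq0$, then $M\cong N\boxtimes W[d]$ for a simple perverse sheaf $N$ on $Y$.*

Proof. The functor $\pi_Y^*[d]$ is exact for the perverse $t$-structure, so its right adjoint $\pi_{Y*}[-d]$ is left exact. Thus $K$ lies in perverse degrees at least $-d$. With $N_0={}^p\mathcal H^{-d}(K)$, truncation gives a nonzero morphism $N_0[d]\to K$. By adjunction we get a nonzero morphism of perverse sheaves
$$
N_0\boxtimes W[d]\longrightarrow M.
$$
So $M$ is a constituent of $N_0\boxtimes W[d]$. External products of simple perverse sheaves with complex coefficients are simple. Hence these constituents are the $N\boxtimes W[d]$, with $N$ a constituent of $N_0$. QED

Proof of Theorem 2. Shrink $S$ so that the cohomology sheaves of $\pi_{S*}(M\otimes L_\chi)$ are local systems. The restriction of $M$ is nonzero, so it is still simple.

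For general $s\in S(k)$, the complex $M|_{A\times\{s\}}[-d]$ is perverse. It belongs to $D_{\mathcal G}(A)\subset D_{\mathcal C}(A)$. By Lemma 5, base change and Theorem 1,
$$
\pi_{S*}(M\otimes L_\chi)=V[d]
$$
with $V$ a semisimple local system. So $W$ is a direct summand of $V$, and $H^0(S,V\otimes W^\vee)\neq0$.

Now compute this group using the other projection. Put $K=\pi_{A*}(M\otimes\pi_S^*W^\vee)$. Because $W\in\mathcal C$, Lemma 1 shows that the perverse cohomology sheaves of $K$ belong to $D_{\mathcal C}(A)$. Theorem 1 applies to each of them. Therefore
$$
H^0(S,V\otimes W^\vee)=H^{-d}(A,K\otimes L_\chi)=H^0\big(A,{}^p\mathcal H^{-d}(K)\otimes L_\chi\big).
$$
Thus ${}^p\mathcal H^{-d}(K)\neq0$, and $M\cong N\boxtimes W[d]$ by Lemma 6.

Finally, choose $a\in A(k)$ at which $N$ has nonzero stalk. Then $W$ is a summand of a cohomology sheaf of $M|_{\{a\}\times S}\in D_{\mathcal G}(S)$. QED

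**Remark 2.** The monodromy of such direct images for generic characters of an abelian variety is studied in [LS] and [JKLM]. The idea that invariants of the monodromy detect constant families appears there. In Theorem 2 the character is prescribed and $W$ may depend on it, so generic vanishing would not be enough.

## 6. The exponential factor.

Let $x$ be the coordinate on $\mathbf A^1$. I identify regular holonomic $\mathcal D$-modules with perverse sheaves, so that $g_+$ corresponds to $g_*$.

**Lemma 7.** *Let $M$ be a simple perverse sheaf on $\mathbf A^1\times S$. Let $W$ be an irreducible regular connection on $S$ which is generically a factor of a cohomology module of $\pi_{S+}(M\otimes e^x)$. Then, after shrinking $S$, one has $M\cong N\boxtimes W[d]$ for a simple perverse sheaf $N$ on $\mathbf A^1$.*

Proof. For any regular holonomic module $R$ on $\mathbf A^1\times S$, the direct image $\pi_{S+}(R\otimes e^x)$ is the complex
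$$
\partial_x+1:R\longrightarrow R
$$
in degrees $-1$ and $0$. If $R_0$ is the kernel, then $e^{-x}\boxtimes R_0$ embeds in $R$. Since $R$ is regular, $R_0=0$. So the direct image is concentrated in degree zero. This holds in particular when $S$ is a point.

Shrink $S$ so that the closure in $\mathbf P^1\times S$ of the singular locus of $M$ does not meet $\{\infty\}\times S$. Let $j:\mathbf A^1\times S\to\mathbf P^1\times S$ be the inclusion. I claim that $j_+(M\otimes e^x)$ is simple.

Put $z=1/x$. Near $z=0$ this module is either zero or of the form $\Lambda[1/z]$, where $\Lambda$ is a vector bundle stable under $z\partial_z+1/z$. The operator $z^2\partial_z$ preserves each $z^n\Lambda$ and acts as $-1$ on $z^n\Lambda/z^{n+1}\Lambda$. By Nakayama's lemma, a submodule containing $z^n\Lambda$ contains $z^{n-2}\Lambda$, and hence all of $\Lambda[1/z]$. A nonzero submodule of $j_+(M\otimes e^x)$ is the whole module away from $z=0$, because $M$ is simple. So it contains some $z^n\Lambda$. This proves the claim.

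By Mochizuki's theorem, $V=\pi_{S+}(M\otimes e^x)$ is semisimple, so $W$ is a direct summand of $V$. Let $c$ be the map from $\mathbf A^1$ to a point, and put
$$
K=\pi_{\mathbf A^1+}(M\otimes\pi_S^*W^\vee).
$$
This complex is regular holonomic, because $W$ is regular. The projection formula and the first paragraph give
$$
0\neq\operatorname{Hom}(W,V)=H^{-d}c_+(K\otimes e^x)=H^0c_+\big(\mathcal H^{-d}(K)\otimes e^x\big).
$$
Hence $\mathcal H^{-d}(K)\neq0$, and Lemma 6 applies. QED

## 7. Connections of Euler type.

**Theorem 3.** *Let $W$ be an irreducible connection of Euler type. If $W$ has regular singularities, then properties a)–e) are equivalent. If $W$ is globally nilpotent, then it is of geometric origin, with no regularity assumption.*

It remains to bring an arbitrary rank one system to nondegenerate form.

**Lemma 8.** *Let $L$ be a rank one local system on a smooth irreducible variety $X$. There exist a morphism $\alpha:X\to A$ to a semi-abelian variety (possibly a point), a nondegenerate character $\chi$, and a rank one system $L_0$ of finite order, such that*
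$$
L\cong L_0\otimes\alpha^*L_\chi. \tag{7.1}
$$

Proof. The quasi-Albanese morphism of $X$ is defined over $k$, and it identifies $H_1(A,\mathbf Z)$ with $H_1(X,\mathbf Z)$ modulo torsion (see [Ii]). So there is a presentation (7.1) in which $\chi$ may be degenerate. Choose one with $\dim A$ minimal.

Suppose that $\chi$ has finite order on $\pi_1(B)$ for a connected subgroup $B\ne0$. The exact sequence of free abelian groups
$$
0\to\pi_1(B)\to\pi_1(A)\to\pi_1(A/B)\to0
$$
splits. Thus $\chi$ is the product of a character of finite order and a character of $\pi_1(A/B)$. Absorbing the first into $L_0$ gives a presentation through $A/B$, which contradicts minimality. QED

Proof of Theorem 3. By Lemmas 2, 3 and 4, property a) implies the others. Global nilpotence implies regularity. So it is enough to show that a regular $W$ of Euler type which belongs to an admissible class is of geometric origin.

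Let $W$ be a factor of (1.2). Put $Y=\mathbf A^1\times S$ and $g=(h,f):X\to Y$. By the projection formula and (7.1),
$$
f_+(L\otimes e^h)=\pi_{S+}(g_+L\otimes e^x),\qquad g_*L=\pi_{Y*}\big((\alpha,g)_*L_0\otimes L_\chi\big).
$$
The complex $(\alpha,g)_*L_0$ belongs to $D_{\mathcal G}(A\times Y)$. By Lemma 1, it is an iterated extension of shifts of simple perverse sheaves of that category. By the long exact sequences, for one of these sheaves, say $M$, the connection $W$ is a factor of a cohomology module of
$$
\pi_{S+}\big(\pi_{Y*}(M\otimes L_\chi)\otimes e^x\big).
$$

By Lemma 5, $\pi_{Y*}(M\otimes L_\chi)$ is a direct sum of shifts of simple perverse sheaves. By Lemma 7, after shrinking $S$, one of these is $N\boxtimes W[d]$. Choose $x_0\in k$ at which $N$ has nonzero stalk, and put
$$
M_0=M|_{A\times\{x_0\}\times S}\in D_{\mathcal G}(A\times S).
$$
Lemma 5 allows us to replace $\pi_{Y*}$ by $\pi_{Y!}$ and to apply base change. It follows that $W$ is a summand of a cohomology sheaf of
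$$
\pi_{Y*}(M\otimes L_\chi)|_{\{x_0\}\times S}\cong\pi_{S*}(M_0\otimes L_\chi).
$$
Break up $M_0$ into simple perverse sheaves by Lemma 1. For one of them the hypotheses of Theorem 2 hold. Hence $W$ is of geometric origin. QED

**Remark 3.** The proof uses only that $L_0\in\mathcal G$. So the theorem remains true if $L$ is tensored with any local system whose factors are of geometric origin. The integrand in (1.1) may therefore also contain algebraic functions, logarithms and periods. Irregular rank one connections that are not of the form $L\otimes e^h$ are not treated here.

**7.1. $G$-functions.** Let $S$ be an open subset of the line. By an *Euler–Laplace integral* I mean a function $\varphi(v)$, where $v$ is a rational section of some $V^i$ and $\varphi$ is a local horizontal section of the dual connection. Integration over a horizontal family of twisted cycles of rapid decay, as in (1.1), gives such a $\varphi$.

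**Theorem 4.** *Suppose that a branch of a $G$-function $y$ is a linear combination of Euler–Laplace integrals. Then every irreducible factor of the minimal differential operator of $y$ is of geometric origin.*

Proof. The map $v\mapsto\varphi(v)$ commutes with differentiation. So the differential module generated by $y$ over $\mathbf C(s)$ is a subquotient of a direct sum of connections (1.2), and its factors are of Euler type.

The minimal operator of $y$ is defined over a number field. By the theorems of Chudnovsky and of Bombieri–André, its generic radii of convergence $R_v$ satisfy $\sum_v\log^+(1/R_v)<\infty$. At all but finitely many of the places where the $p$-curvature is not nilpotent, $R_v=|p|_v^{1/(p-1)}$. For both facts see [DGS], Chapters III, VII and VIII. Hence the operator is globally nilpotent in the sense of (3.1). So are its factors, and Theorem 3 applies. QED

**7.2. Transcendence of the monodromy.**

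**Theorem 5.** *i) Suppose that the connection $L$ in (1.2) is defined over $k$. Then every regular irreducible factor of $V^i$ is either of geometric origin or has a monodromy matrix with transcendental trace.*

*ii) Let $X\subset A\times S$ be a smooth irreducible closed subvariety which dominates $S$ and is not of the form $Z\times S$. Let $f:X\to S$ be the projection, and let $\chi$ be nondegenerate. Then no irreducible factor of the generic local systems $R^if_*L_\chi$ has any of the properties a)–e).*

Proof. In i), the connection $V^i$ and its factors are defined over $k$. A regular factor with algebraic traces has property c), so it is geometric by Theorem 3.

In ii), a factor with one of the five properties would belong to an admissible class. Apply Theorem 2 to $M=\mathbf C_X[\dim X]$. It shows that $X$ is a product over a dense open subset of $S$. Since $X$ is closed and irreducible, it would be a product over all of $S$. QED

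For example, take $h=0$ in (1.1), and suppose that $x_1,\dots,x_n$ are among the $P_j$ and that some $P_j$ depends on $s$. The $P_j$ embed the complement of their zeros in $\mathbf G_m^m\times S$ as a nonconstant family of closed subvarieties. If $1,\lambda_1,\dots,\lambda_m$ are linearly independent over $\mathbf Q$, the character is nondegenerate, so no factor of the differential system is globally nilpotent. If the $\lambda_j$ are moreover algebraic, every factor has a transcendental monodromy trace. The same conclusions hold for a nonconstant family of smooth closed subvarieties of a simple abelian variety, twisted by any rank one connection over $k$ of infinite order on that abelian variety.
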